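\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{property}{Property}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\eps{{\varepsilon}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cG{{\mathcal G}}
\def\bu{{\mathbf u}}
\def\bw{{\mathbf w}}
\def\bg{{\mathbf g}}
\def\cost{{\mathrm{cost}}}
\def\tsp{{\mathrm{tsp}}}
\def\sav{{\mathrm{sav}}}
\def\diam{{\mathrm{diam}}}

\title[Universal tours in the planar grid]{On the universal traveling salesman problem in the planar grid, and areas that shrink at every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Fix a linear order on the $n\times n$ grid, and visit each subset of the grid in this order. The universal traveling salesman problem asks how small one can make the worst ratio between the length of this path and the length of a shortest path. The published bounds are $(\log n/\log\log n)^{1/6}$ from below and $\log n/\log\log n$ from above. We show that the answer is $(\log n)^{2/3}$, up to powers of $\log\log n$.

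Our main contribution is the lower bound. We derive it from a statement about two-coloured walks in which no order appears. We attach to each scale a bounded quantity of area type, and show that it loses a definite amount from one scale to the next.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Universal tours: a brief history}
Fix a linear order on a planar set. For a finite subset $X$, let $\cost(X)$ be the length of the polygonal path that visits $X$ in this order, and let $\tsp(X)$ be the length of a shortest path through $X$. Put
$$R(n)=\min_{\text{orders on }\{0,\dots,n\}^2}\ \max_{|X|\ge2}\ \frac{\cost(X)}{\tsp(X)}.$$

Platzman and Bartholdi \cite{PB} ordered the square along a space-filling curve and obtained $R(n)\lesssim\log n$. Bertsimas and Grigni \cite{BG} showed that this order does lose a logarithm, and conjectured that every order does. Eades and Mestre \cite{EM} confirmed this for a class of hierarchical orders. For the grid, however, Christodoulou and Sgouritsa \cite{CS} disproved the conjecture by showing $R(n)\lesssim\log n/\log\log n$.

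In the other direction, Hajiaghayi, Kleinberg and Leighton \cite{HKL} proved $R(n)\gtrsim(\log n/\log\log n)^{1/6}$. Kravaris \cite{K} showed that an order on the whole unit square has ratio at least $c\sqrt{\log|X|/\log\log|X|}$ on some arbitrarily large sets $X$, where $c$ depends on the order. He points out that his argument does not improve the bound for the grid, where the gap between the exponents $1/6$ and $1$ remains.

\subsection{Our result, the exponent $2/3$}

\begin{problem}\label{prob}
Which power of $\log n$ describes the growth of $R(n)$?
\end{problem}

\begin{theorem}\label{our}
For all large $n$,
$$\frac{(\log n)^{2/3}}{(\log\log n)^{4/3}}\lesssim R(n)\lesssim(\log n)^{2/3}(\log\log n)^3.$$
\end{theorem}

The sets that we find for the lower bound have at most $n$ points. So the exponent in \cite{K} also rises to $2/3$, with a constant independent of the order. We do not determine the power of $\log\log n$.

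\subsection{Collars and telescoping areas}
Altaf and Cs\"ornyei \cite{AC} characterized the moduli of continuity of functions that can map a subset of $\R^d$ onto a set of positive length. They attach a bounded quantity of volume type to each generation of a hierarchy of sets. Between two suitably chosen generations this quantity loses the measure of a collar, estimated as width times perimeter, and the losses telescope. We share with them the general idea of adding up losses over scales, though we use none of their theorems.

Here is a heuristic account of our argument. Suppose that we pay for the length of a path, and are refunded $\eps$ times the detours that the order makes along it. After some number of scales, the cheapest way to travel looks locally like a norm. At the next scale there is a direction in which the order changes from increasing to decreasing, and travel in that direction becomes cheaper by about $\eps$. This cuts a cap of depth $\eps$ from the dual unit ball. The $1$-neighbourhood of the dual ball then loses a collar of width about $\eps$ along an arc of length at least about $\sqrt\eps$, so its area drops by $\eps^{3/2}$. After $\eps^{-3/2}$ scales the refund must be comparable to the length. There are $\log n$ scales, which suggests the ratio $1/\eps=(\log n)^{2/3}$.

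The difficulty is that the cost is not a norm, since it depends on the position at every scale. We therefore define area by ordered families of distance-like functions, as Burago and Ivanov \cite{BI} and Ivanov \cite{I} do for Finsler surfaces. We add a slack term and an entropy term, which force nearly optimal families to be regular. The use of a neighbourhood to get arcs of length $\sqrt\eps$ is familiar from Dudley's approximation of convex bodies \cite{D}. Collecting backtracks along a path goes back to \cite{BG,HKL}, and detecting them by a point that precedes a thin rectangle comes from \cite{K}.

Section \ref{costs} defines the cost functions. In Section \ref{mainresult} we state a proposition about them and deduce the lower bound. Section \ref{mainproof} proves the proposition. In Section \ref{construction} we describe an order showing that the exponent is sharp.

\begin{notation}
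We write $a\lesssim b$ or $a=O(b)$ when the implied constant is absolute. The length of an interval $J$ is $|J|$. For a periodic function $f$, we write $\langle f\rangle$ for its mean, and $f^{(d)}$ for the function obtained by averaging $f$ over each interval $[jd,(j+1)d)$, $j\in\Z$. We call these intervals $d$-intervals.
\end{notation}

\section{Cost functions}\label{costs}

\subsection{Scales, walks and colours}
Let $\kappa>0$ be a small absolute constant, and let $\eps>0$ be sufficiently small in terms of $\kappa$. In Sections \ref{costs} and \ref{mainproof}, implied constants depend on neither. Let $A$ be the power of $2$ with $\eps^{-4}\le A<2\eps^{-4}$, and put
$$D=\frac{\kappa^5\eps^{3/2}}{\log A},\qquad N=\Big\lceil\frac1{\kappa D}\Big\rceil,\qquad n=A^{6N+1}.$$
Then $N\le\eps^{-2}$, and errors $O(\eps^2)$ are much smaller than $D$. In \emph{generation} $k$, where $0\le k\le N$, we use the lengths
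$$s=A^{6k},\quad r=As,\quad t=A^2s,\quad T=A^3s,\quad \ell=A^4s,\quad U=A^5s.$$
A superscript $+$ refers to generation $k+1$, so $s^+=A^6s$ and $r^+=A^7s$.

The multiples of $s$ in $[0,n]$ are the \emph{junctions}, and the intervals between consecutive junctions are the \emph{blocks}. Let $J$ be an interval between two junctions. A \emph{walk} over $J$ from $a$ to $b$ is a polygonal path from $(\min J,a)$ to $(\max J,b)$ made of \emph{steps} and \emph{jumps}. A step is a segment crossing one block from left to right. A jump is a vertical segment over a junction. A \emph{cell} consists of $t/s$ consecutive steps.

A \emph{colouring} gives a colour $+$ or $-$ to every possible cell of every generation $k<N$. We require it to be Borel and invariant under vertical translation by $2n$.

\subsection{The functions $S_I$}
Fix a colouring. For a block $I$ of generation $0$ put $S_I(a,b)=\max(|b-a|,10)$.

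Suppose that $S_I$ is defined in generation $k$. A \emph{piece} of a walk is a run of consecutive steps and jumps. Its \emph{charge} is the sum of the values $S_I$ of its steps and the lengths of its jumps. Its \emph{bonus} is $mt$, where $m$ is largest such that the piece contains $2m$ disjoint cells, $m$ of each colour. Its \emph{rise} is its final height minus its initial height, and its \emph{price} is
$$\max(|\text{rise}|,\ \text{charge}-\eps\cdot\text{bonus}).$$
For $\theta\ge s$, let $S_J^\theta(a,b)$ be the infimum of the total price, over all walks over $J$ from $a$ to $b$ and all their divisions into pieces of width at most $\theta$. For a block $I^+$ of generation $k+1$ we put $S_{I^+}=S^U_{I^+}$.

\begin{property}\label{P1}
$S_J^\theta$ is $1$-Lipschitz in each variable, is unchanged when both variables are shifted by $2n$, and satisfies
$$|b-a|\le S^\theta_J(a,b)\le\max(|b-a|,10|J|).$$
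\end{property}

This follows by induction. We get the Lipschitz bound by adding a jump, and the upper bound from the straight walk. It also follows that $S_I^\theta=S_I$ for a single block.

\begin{property}\label{P2}
If $a\le a'$ and $b\le b'$, then
$$S^\theta_J(a,b)+S^\theta_J(a',b')\le S^\theta_J(a,b')+S^\theta_J(a',b)+50\theta.$$
\end{property}

Indeed, a walk from $a$ to $b'$ meets a walk from $a'$ to $b$. Delete from each a piece containing the meeting point, and join the start of each deleted piece to the end of the other by a straight walk (or a jump). The vertical variation of a deleted piece is at most its price plus $\theta$. The two new connections cost at most the sum of these variations plus $40\theta$.

\subsection{The two colourings of an order}
Fix an order on $\{0,\dots,n\}^2$. Fold $\{0,\dots,n\}\times\Z$ onto the grid by reflections in horizontal lines, and compare points by their images. The \emph{tube} of a cell over $[c,c+t]$ is the set of lattice points with abscissa in $[c,c+t)$ that lie within distance $r$ of one of its steps. The \emph{marked point} of the cell is an earliest point of its tube. We colour the cell $+$ if this point has abscissa less than $c+t/2$, and $-$ otherwise.

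This is the first colouring. The second is defined in the same way after interchanging the two coordinates of the grid.

By a \emph{line} we mean a walk without jumps of constant slope $v=\pm1$. Given $z=(z_1,z_2)$, let $c$ be the last junction not exceeding $z_1$. The \emph{test cells} at $(z,v)$ are the cells of the line of slope $v$ through $z$ that start at $c+jt/4$, $|j|\le8$.

\begin{property}\label{P3}
Let $z\in[4t,n-4t]^2$. Suppose that all test cells at $(z,v)$ have colour $c_1$ in the first colouring, and all test cells at $((z_2,z_1),v)$ have colour $c_2$ in the second. Then $c_2=vc_1$.
\end{property}

To see this, draw both families of tubes in the original grid. They lie in the $r$-neighbourhood of one straight line. Measure position along it by the abscissa, starting from $z_1$, in units of $t$. For $|j|\le4$, each family has a tube that fills this neighbourhood over $[j/4,j/4+1]$, up to an error $O(1/A)$ at the ends.

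If $c_2\ne vc_1$, then the tubes of one family have their earliest points on the left, and those of the other have them on the right. Take the tubes with $0\le j\le4$ from the former and those with $-4\le j\le1$ from the latter. Let $p$ be the earliest point of their union. If its position is at least $0.6$, it lies in the right half of one of the former. Otherwise it lies in the left half of one of the latter. Both are impossible.

\section{Main result}\label{mainresult}

\subsection{Main result for coloured walks}
Properties \ref{P1} and \ref{P2} hold for every colouring. From the order we keep only Property \ref{P3}.

\begin{proposition}\label{propo}
Suppose that two colourings satisfy Property \ref{P3} in every generation $k<N$. Then for one of them there are a block $I$ of some generation $k\le N$ and heights $a,b$ with $S_I(a,b)<9|I|$.
\end{proposition}

\subsection{Our answer to Problem \ref{prob}}

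\begin{lemma}\label{real}
Suppose that $S_I(a,b)<9|I|$ for one of the two colourings of an order. Then the grid has a subset $X$ with $2\le|X|\le n$ and $\cost(X)\gtrsim\tsp(X)/\eps$.
\end{lemma}

\begin{proof}
Choose a nearly optimal walk in the definition of $S_I(a,b)$, together with its pieces and the cells giving their bonuses. Do the same for each of its steps, and continue down to generation $0$. We obtain a walk $\Gamma$ of generation $0$. Let $\Lambda\ge10|I|$ be its charge, and let $G$ be the sum of the bonuses of all generations. If the choices are close enough to optimal, then $\Lambda-\eps G<9|I|$, so $\eps G\ge\Lambda/10$. Let $X$ be the set of marked points of the chosen cells. At most $|I|/t$ of them belong to generation $k$.

The bonuses inside a step of generation $k$ add up to at most $Ns$. So the part of $\Gamma$ that replaces the step has vertical variation at most $|\text{rise}|+(N+11)s$. This part therefore lies within $r/2$ of the step, and the step lies within $s$ of it. This has two consequences.
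\begin{itemize}
\item A marked point of generation $k$ is within $2r$ of $\Gamma$. Hence $\tsp(X)\lesssim\Lambda+N|I|/A\lesssim\Lambda$.
\item The tube of a chosen cell over $[c,c+t]$ contains all marked points of lower generations with abscissa in $[c,c+t)$.
\end{itemize}

Fold $X$ into the grid. This keeps the abscissae and does not increase $\tsp(X)$. Let $\iota(p)$ be the horizontal distance from $p\in X$ to the set of earlier points of $X$, with $\iota(p)=|I|$ for the first point. Then $\sum\iota(p)\le\cost(X)+|I|$.

Consider a chosen walk of generation $k$, over a block $I^+$ that carries no marked point of a higher generation. Start with the interior of $I^+$. Split the current open interval at the abscissa of the earliest point $p\in X$ over it, and discard the shorter part. That part has length at most $\iota(p)$. Repeat until no point is left, and pick $x^\circ$ in the final interval.

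Take a chosen cell of colour $-$ over $[c,c+t]$, to the left of $x^\circ$. Its marked point stays over the current interval as long as the left end of that interval is at most $c$. So at some split the left end passes $c$. The splitting point cannot have abscissa in $(c,c+t/2)$, since it would then lie in the tube and precede the marked point. Hence $[c,c+t/2]$ lies in one discarded interval. Likewise, so does the second half of each chosen cell of colour $+$ to the right of $x^\circ$. The bonuses of this walk therefore add up to at most $U$ plus twice the total length of the discarded intervals of length at least $t/2$.

A point $p$ accounts for at most one such interval in each generation, of length in $[t/2,s^+]$. These lengths grow geometrically, so their sum is at most $2\iota(p)$. In each generation the omitted blocks $I^+$ have total length $O(|I|/A)$. Thus $G\le4\cost(X)+O(|I|)$, and the lemma follows.
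\end{proof}

For fixed $\kappa$, $\log n$ is comparable to $\eps^{-3/2}\log^2(1/\eps)$. Since $R$ is nondecreasing, Proposition \ref{propo} and Lemma \ref{real} give the lower bound in Theorem \ref{our}.

\section{Proof of Proposition \ref{propo}}\label{mainproof}

\subsection{Beginning of the proof}
Assume that $S_I\ge9|I|$ for all blocks of both colourings. Then
\begin{equation}\label{uncap}
\text{price}=\text{charge}-\eps\cdot\text{bonus}\qquad\text{whenever }|\text{rise}|\le8\cdot\text{width}.
\end{equation}
Fix a colouring and a generation $k<N$. Put
$$q(v)=v^2+3|v-1|+3|v+1|,\qquad C_J(a,b)=S_J^U(a,b)+|J|\,q\Big(\frac{b-a}{|J|}\Big).$$
Adding $q$ corresponds to taking a neighbourhood of the dual ball. For adjacent intervals we have $C_{J\cup J'}(a,c)\le C_J(a,b)+C_{J'}(b,c)$.

Let $\gamma$ be a walk without jumps. Write $C_J(\gamma)$ for the value of $C_J$ at its heights over the ends of $J$, and $v_J$ for its mean slope over $J$. Its \emph{saving} is
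$$\sav_J(\gamma)=\sum_{I\subset J}C_I(\gamma)-C_J(\gamma).$$
Savings are superadditive in $J$. The term $S$ contributes a nonnegative amount, and the term $q$ gives
\begin{equation}\label{energy}
\sav_J(\gamma)\ge\sum_{I\subset J}s(v_I-v_J)^2.
\end{equation}

For a junction $x$ put $J_h=[x,x+2^hT]$, $0\le h\le2\log_2A$. A walk without jumps over $[x,x+U]$ is \emph{stable} if $\sav_{J_h}\le\kappa\eps|J_h|$ for all $h$. It is \emph{tame} if also $|v_{J_0}|\le2$.

\begin{lemma}\label{tame}
A tame walk has a colour $c$ such that, for every $h$, it has at most $3\kappa|J_h|/t$ disjoint cells of colour $-c$ over $J_h$. Two tame walks that are within $\kappa\eps U$ of each other over $x+U/2$ and over $x+U$ have the same colour.
\end{lemma}

\begin{proof}
By \eqref{energy}, $|v_{J_{h+1}}-v_{J_h}|\lesssim\sqrt\eps$, so $|v_{J_h}|\le3$ for all $h$. By \eqref{uncap}, the part over $J_h$, taken as one piece, has bonus at most $\kappa|J_h|$. If there are $m$ disjoint cells of colour $+$ and $m$ disjoint cells of colour $-$, then the first half of one family is disjoint from the last half of the other, and the bonus is at least $\lfloor m/2\rfloor t$. This gives a colour for each $h$. Most cells of a tiling of $J_h$ have this colour, so it is the same for $h$ and $h+1$.

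If two close tame walks had different colours, we could exchange their second halves, using jumps to keep the endpoints. Each new walk would have bonus at least $U/3$. The two savings would add up to at least $2\eps U/3-4\kappa\eps U$, contradicting stability.
\end{proof}

We call the $\ell$-intervals of heights \emph{windows}, and count them modulo $2n$. By Lemma \ref{tame}, the stable lines of a given slope that start over $x$ in a window $Y$ have one colour. We say that $Y$ is \emph{split} at $x$ if for both slopes all but a proportion $\kappa$ of the lines starting in $Y$ are stable, and the two colours differ. A junction $x$ is \emph{active} if $[x,x+U]$ lies in one block of generation $k+1$ and at least $1/20$ of the windows are split at $x$. Let $\alpha_k$ be the proportion of active junctions in $[0,n)$.

Let $\Psi_k$ be the mean of $S_I(y,y\pm s)/s$ over blocks, heights and signs. Then $0\le\Psi_k\le10$, and $\Psi_k-\Psi_{k+1}\ge0$ is the mean of $\sav_{I^+}/s^+$ over lines.

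\begin{lemma}\label{active}
If $\Psi_k-\Psi_{k+1}\le D$ for both colourings, then $\alpha_k\ge1/20$ for one of them.
\end{lemma}

\begin{proof}
We ignore the proportion $O(1/A)$ of junctions $x$ for which $[x,x+U]$ is not in one block $I^+$. By superadditivity, the mean of $\sav_{J_h}/|J_h|$ over $x$ and over lines is $O(D)$. So the proportion of unstable lines is $O(D\log A/(\kappa\eps))=O(\sqrt\eps)$.

Choose $z$ uniformly in $[0,n]^2$, and $x$ uniformly among the junctions in $(z_1-T,z_1]$. Up to boundary effects of probability $O(1/A)$, the junction $x$, the number $z_1-x$ and the starting height of either line through $z$ are uniform and independent. So with probability $1-O(\kappa)$ the following hold:
\begin{itemize}
\item both lines through $z$ are stable and start in the window $Y\ni z_2$;
\item for both slopes, all but a proportion $\kappa$ of the lines starting in $Y$ are stable;
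\item every test cell at $(z,\pm1)$ has the colour of its line.
\end{itemize}
The same holds for the second colouring at $(z_2,z_1)$. By Property \ref{P3}, the window is then split in one of the two colourings. For one colouring this has probability at least $1/3$. As $[0,n]$ is half a period, at least $1/7$ of all pairs $(x,Y)$ are split for it. This gives $\alpha_k\ge1/20$.
\end{proof}

The rest of the section proves the following lemma.

\begin{lemma}\label{key}
For each colouring there are numbers $\Phi_0,\dots,\Phi_N$ with $|\Phi_k|\lesssim1$ and
$$\Phi_k-\Phi_{k+1}\ge D\alpha_k-O(\eps^2).$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{propo} from Lemma \ref{key}]
Add up $\Phi_k+\Psi_k$ over the two colourings. By Lemmas \ref{active} and \ref{key}, this bounded quantity drops by at least $D/40$ in each generation. Hence $1/\kappa\le ND\lesssim1$, which is false for small $\kappa$.
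\end{proof}

\subsection{Fans and areas}
Suppose that $\theta\le4|J|/A$. Average $S_J^\theta$ over centred squares of side $(50\theta|J|)^{1/2}=O(\eps^2|J|)$. By Property \ref{P2}, the mixed derivative of the result is at most $1/|J|$. Add $|J|q(v)$, where $v=(b-a)/|J|$. We call the resulting function $K$ a \emph{kernel}. It has these properties:
\begin{enumerate}
\item[(K1)] $K-|J|q(v)$ is $1$-Lipschitz in each variable and equals $S^\theta_J+O(\eps^2|J|)$.
\item[(K2)] If $a\le a'$ and $b\le b'$, then
$$K(a,b)+K(a',b')+(a'-a)(b'-b)/|J|\le K(a,b')+K(a',b).$$
\item[(K3)] $K\ge|J|(v^2+7|v|)$, with equality for $|v|\ge11$.
\end{enumerate}
We use two kinds of kernels. For a block $I$, the kernel $K_I$ comes from $S_I$ (no averaging is needed in generation $0$). For $T/2\le|J|\le T$, the kernel $K_J'$ comes from $S_J^{2t}$.

A \emph{fan} with $m$ sides is a list $\bu=(u_0,\dots,u_m)$ of Lipschitz functions on $\R$ with $2n$-periodic derivatives
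$$-29=u_0'\le u_1'\le\dots\le u_m'=29.$$
Side $i$ has \emph{density} $\rho_i=u_i'-u_{i-1}'$. Two fans $\bu,\bw$ with $m$ sides are \emph{matched} if all $f_i=w_i-u_i$ are $2n$-periodic. Their \emph{area} is
$$\cA(\bu,\bw)=\frac14\sum_{i=1}^m\big\langle(f_{i-1}+f_i)(\rho_i^{\bu}+\rho_i^{\bw})\big\rangle.$$
Area is additive: $\cA(\bu,\bg)+\cA(\bg,\bw)=\cA(\bu,\bw)$. This amounts to the symmetry of the form $\sum_i\langle(f_{i-1}+f_i)(g_i-g_{i-1})'\rangle$ on periodic lists whose first and last entries are constant. Integrating by parts, the difference between this form and its transpose is $2\sum_i\langle f_ig_i'-f_{i-1}g_{i-1}'\rangle=0$.

Put $\psi_i=u_i-u_{i-1}$ and $\phi_i=w_i-w_{i-1}$. If $\psi_i$ is not constant, then for almost every $z$ there are unique $a,b$ with $\psi_i(a)=\phi_i(b)=z$. We call $(i,z)$ a \emph{leaf} of side $i$ from $a$ to $b$. Let $\mu$ be the measure $dz/2n$ on leaves, taken over one period. Its total mass is $58$. The starting points and endpoints of the leaves of side $i$ have densities $\rho_i^\bu/2n$ and $\rho_i^\bw/2n$.

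For a cost function $F$, the \emph{slack} of the leaf is $e=F(a,b)+u_i(a)-w_i(b)$. It is unchanged if we replace $i$ by $i-1$. Put
$$\cB(F;\bu,\bw)=\cA(\bu,\bw)+\frac18\int e\,d\mu.$$

For a kernel $K$, define $\bw=K\bu$ by $w_i(b)=\min_a(u_i(a)+K(a,b))$, and put
$$E_i(a,b)=K(a,b)+u_i(a)-w_i(b)\ge0.$$
Each $E_i$ satisfies (K2). By (K3), every minimizer has $|b-a|\le11|J|$.

\begin{lemma}\label{basic}
$\bw=K\bu$ is a fan matched with $\bu$. For a leaf of side $i$ from $a$ to $b$, with slack $e$:
\begin{enumerate}[(i)]
\item there are $a_i\le a\le a_{i-1}$ with $E_i(a_i,b)=E_{i-1}(a_{i-1},b)=0$, and so $|b-a|\le11|J|$;
\item $e\le\max(E_{i-1}(a,b'),E_i(a,b'))$ for every $b'$.
\end{enumerate}
Moreover, let $\bw^*$ be a matched fan with $\Delta_i=w_i^*-w_i\ge0$, and let $b^*$ denote the endpoint of a leaf of $(\bu,\bw^*)$. Then
\begin{equation}\label{raise}
\cB(K;\bu,\bw)\le\cB(K;\bu,\bw^*)-\frac18\int(\Delta_{i-1}+\Delta_i)(b^*)\,d\mu.
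\end{equation}
\end{lemma}

\begin{proof}
By (K3), $w_0=u_0-121|J|$ and $w_m=u_m-121|J|$. Let $b<b'$. Let $a$ be a minimizer for $w_{i-1}(b)$, and $a'$ one for $w_i(b')$. Test $w_i(b)$ with $\min(a,a')$ and $w_{i-1}(b')$ with $\max(a,a')$. This gives $\phi_i(b)\le\phi_i(b')$, by the monotonicity of $\psi_i$ if $a\le a'$, and by (K2) otherwise. So $\bw$ is a fan, clearly matched with $\bu$.

Part (i) follows from $E_i-E_{i-1}=\psi_i(a)-\phi_i(b)$. If $b'\ge b$, then (K2) at $a\le a_{i-1}$ gives $E_{i-1}(a,b)\le E_{i-1}(a,b')$. If $b'\le b$, then (K2) at $a_i\le a$ gives $E_i(a,b)\le E_i(a,b')$. This is (ii).

By (ii) with $b'=b^*$, the slack of a leaf drops by at most $(\Delta_{i-1}+\Delta_i)(b^*)$ when $\bw$ is replaced by $\bw^*$. The area grows by $\cA(\bw,\bw^*)\ge\frac14\int(\Delta_{i-1}+\Delta_i)(b^*)\,d\mu$. This proves \eqref{raise}.
\end{proof}

\subsection{The numbers $\Phi_k$}
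The \emph{entropy} of a fan at resolution $d$ is
$$H_d(\bu)=\sum_i\big\langle\rho_i^{(d)}\log(58/\rho_i^{(d)})\big\rangle\ge0.$$
All our fans will have at most $2^N$ sides. If the leaves of a matched pair move by $O(d/A)$, then the averaged densities change by $O(1/A)$ in total mean. The entropy then changes by $O(A^{-1}\log(2^NA))$, that is,
\begin{equation}\label{cont}
|H_d(\bu)-H_d(\bw)|=O(\eps^2).
\end{equation}

Let $\tau=\kappa\eps/16$. For a block $I$ of generation $k$, the \emph{value} of a fan is
$$\cB(K_I;\bu,K_I\bu)/s-\tau H_r(\bu).$$
Let $\Phi_I$ be the supremum of the value over fans with at most $2^{N-k}$ sides, and let $\Phi_k$ be the mean of $\Phi_I$ over the blocks. We have $|\cB|\lesssim s$ by Lemma \ref{basic}(i), and a fan with one side has entropy $0$. So $|\Phi_k|\lesssim1$.

The next lemma is our collar estimate. It says that slack, integrated over leaves, can be turned into area.

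\begin{lemma}\label{collar}
Let $\bu$ have at most $2^{N-k-1}$ sides and value $\Phi_I-\delta$. Let $Z$ be a set of leaves of $(\bu,K_I\bu)$. Call a leaf exceptional if among the leaves of its side that end within $3r$ of it, some are in $Z$ and some are not. If the exceptional leaves have measure $O(1/A)$, then
$$\delta\ge\frac1{8s}\int_Ze\,d\mu-\tau\mu(Z)-O(\eps^2).$$
\end{lemma}

\begin{proof}
Write $K=K_I$ and $\bw=K\bu$. We first lower $\bu$ to
$$\tilde u_i(a)=\max_b(w_i(b)-K(a,b)).$$
Then $\tilde\bu\le\bu$ and $K\tilde\bu=\bw$. Apply Lemma \ref{basic} to the transposed kernel and the fan $(-w_m,\dots,-w_0)$. It shows that $\tilde\bu$ is a fan, and that a leaf of $(\tilde\bu,\bw)$ from $\tilde a$ to $b$ has slack
\begin{equation}\label{mirror}
\tilde e\le\max(\tilde E_{i-1}(a',b),\tilde E_i(a',b))\quad\text{for every }a'.
\end{equation}

Let the same leaf of $(\bu,\bw)$ start at $a$, and suppose that $a\le\tilde a$. There are zeros $(a_i,b)$ and $(a,b')$ of $\tilde E_i$ with $a_i\le a$. If $b'\le b$, then (K2) gives $\tilde E_i(a,b)=0$. If $b'\ge b$, it gives $\tilde E_i(a,b)\le\tilde e$. Hence $e\le\tilde e+(u_i-\tilde u_i)(a)$. If $a\ge\tilde a$, the same holds with $i-1$. Therefore
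\begin{equation}\label{lower}
\cA(\tilde\bu,\bu)\ge\frac14\int(e-\tilde e)_+\,d\mu.
\end{equation}

Next we split each side $i$ that has leaves. Write $\psi=\tilde u_i-\tilde u_{i-1}$ and $\phi=\phi_i$. Let $f(z)$ have derivative $1/2$ where $(i,z)\in Z$, and $0$ elsewhere. Insert $g=\tilde u_{i-1}+f(\psi)$ into $\tilde\bu$. As $\tilde E_{i-1}(a,b)\ge(\phi(b)-\psi(a))_+$, we have
$$Kg=w_{i-1}+f(\phi)+\xi$$
with $\xi\ge0$ periodic. The insertion changes the area by
$$\tfrac14\big\langle(f(\phi)+\xi-f(\psi))(\psi+\phi)'-(\phi-\psi)(f(\psi)+f(\phi)+\xi)'\big\rangle=\tfrac12\langle\xi\phi'\rangle.$$
Here the terms without $\xi$ drop out, because they are the derivative of the periodic function $2\int_\psi^\phi f-(\phi-\psi)(f(\phi)+f(\psi))$.

Take a leaf that is not exceptional and ends at $b$. If it is in $Z$, then $g=(\tilde u_{i-1}+\tilde u_i)/2+\text{const}$ within $11s$ of $b$, so $\xi(b)\ge\tilde e/2$ by \eqref{mirror}. If it is not in $Z$, then $g=\tilde u_{i-1}+\text{const}$ there, and the leaf survives in the new fan with slack $\tilde e$. All slacks lie between $0$ and $O(s)$. So, up to $O(s/A)$, the new fan has
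\begin{align*}
\cB&\ge\cA(\bu,\bw)+\cA(\tilde\bu,\bu)+\frac18\int\tilde e\,d\mu+\frac18\int_Z\tilde e\,d\mu\\
&\ge\cB(K;\bu,\bw)+\frac18\int_Ze\,d\mu,
\end{align*}
by \eqref{lower}.

Lowering changes the entropy by $O(\eps^2)$. Splitting affects a side only on the $r$-intervals where it has leaves of $Z$, and there it adds at most $\log2$ per unit mass. So the entropy grows by at most $\mu(Z)+O(\eps^2)$. The new fan has at most $2^{N-k}$ sides, so its value is at most $\Phi_I$.
\end{proof}

\subsection{From one generation to the next}
Let $\bu$ be a fan with at most $2^{N-k-1}$ sides, and let $x$ be a junction. A \emph{round} from $(x,\bu)$ is an interval $J=[x,x']$ with $s\le|J|\le U$, together with a fan $\bw$ obtained in one of two ways. In a \emph{plain} round we apply the kernels $K_I$, $I\subset J$, in turn. In a \emph{direct} round we have $T/2\le|J|\le T$ and $\bw=K'_J\bu$. The \emph{gain} of a round is
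$$\cG=\sum_{I\subset J}s\Phi_I+\tau|J|H_{r^+}(\bu)-\cB(C_J;\bu,\bw).$$

In a plain round, let $\bg_y$ be the fan over the junction $y$. Leaves with the same $(i,z)$ join up into walks without jumps, which we also call leaves. For $I=[y,y+s]$, let $e_I$ be the slack in $I$, and let $\Phi_I-\delta_I$ be the value of $\bg_y$. Put $\eta(y)=H_{r^+}(\bg_y)-H_r(\bg_y)$. Both $\delta_I$ and $\eta$ are nonnegative. Additivity of area, (K1) and \eqref{cont} give
\begin{equation}\label{plain}
\cG=\sum_{I\subset J}s\big(\delta_I+\tau\eta(\min I)\big)+\frac18\int\sav_J\,d\mu+O(\eps^2|J|).
\end{equation}

\begin{lemma}\label{round}
If $x$ is active, then some round from $(x,\bu)$ has $\cG\ge D|J|$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{key} from Lemma \ref{round}]
Let $\bu$ be a fan in the definition of $\Phi_{I^+}$. Cross $I^+$ by successive rounds. At an active junction use Lemma \ref{round}, and at any other junction use the plain round of one block. The rounds of the first type cover every block that starts at an active junction.

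Let $\bw$ be the last fan. By \eqref{cont}, all intermediate fans have entropy $H_{r^+}(\bu)+O(\eps^2)$. Since area is additive and $C$ is subadditive, $\cB(C_{I^+};\bu,\bw)$ is at most the sum of the corresponding terms for the rounds. Each kernel that we used is at least $C_J-O(\eps^2|J|)$ on its interval $J$. So $\bw^*\ge K_{I^+}\bu$, where $\bw^*$ is $\bw$ plus a constant $O(\eps^2s^+)$. By \eqref{raise},
$$\cB(K_{I^+};\bu,K_{I^+}\bu)-\tau s^+H_{r^+}(\bu)\le\sum_{I\subset I^+}s\Phi_I-\sum\cG+O(\eps^2s^+).$$
Take the supremum over $\bu$ and average over $I^+$.
\end{proof}

\subsection{Good bundles}
It remains to prove Lemma \ref{round}. Suppose that $x$ is active and that every round has $\cG<D|J|$. Applying \eqref{plain} to one block and to the intervals $J_h$, we obtain
\begin{equation}\label{small}
\eta(x)\lesssim\frac D\tau,\qquad \sum_{I\subset J_0}s\big(\delta_I+\tau\eta(\min I)\big)\lesssim DT,\qquad\int\sav_{J_h}\,d\mu\lesssim D|J_h|.
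\end{equation}
Choose a junction $x'\in[x+T/2,x+T)$ with $\eta(x')\lesssim D/\tau$. Choose also a progression of at least $T/5t$ junctions in $[x+t,x+T/2-t]$, with difference $2t$, on which the mean of $\eta$ is $O(D/\tau)$. These are the \emph{switching times}.

From now on, $J=[x,x']$, $\bw=K_J'\bu$, and $E_i$ refers to $K'_J$. Leaves are those of the plain round over $[x,x+U]$, and $a,b$ are their heights over $x,x'$.

Adding a constant $O(\eps^2T)$ to $\bg_{x'}$ gives a fan $\bw^*\ge\bw$. Put $\Delta_i=w_i^*-w_i$. Up to $O(\eps^2T)$, we have $C_J\le K_J'$, and $K'_J$ is at most the sum of the $K_I$ along any leaf. By \eqref{raise} and the computation giving \eqref{plain}, the direct round has gain at least $\frac18\int(\Delta_{i-1}+\Delta_i)(b)\,d\mu-O(\eps^2T)$. Hence
\begin{equation}\label{Delta}
\int(\Delta_{i-1}+\Delta_i)(b)\,d\mu\lesssim DT.
\end{equation}

The \emph{bundle} $(i,Y)$ is the set of leaves of side $i$ that start in the window $Y$. Its \emph{weight} $\sigma_{i,Y}$ is the mean of $\rho^\bu_i$ over $Y$. Let $\bar\rho_i$ be the $r^+$-average of $\rho_i^\bu$, which is constant on $Y$. Let $f_{i,Y,y}$ be the $r$-average of the part of the density of side $i$ of $\bg_y$ that is carried by the bundle. Put
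$$\omega_{i,Y}(y)=\frac1\ell\int_\R\big(\sqrt{f_{i,Y,y}}-\sqrt{\bar\rho_i}\,1_Y\big)^2.$$
For junctions $y\in J_0$,
\begin{equation}\label{hell}
\text{the mean over $Y$ of }\sum_i\omega_{i,Y}(y)\text{ is }O(\eta(y)+1/A).
\end{equation}
Indeed, $p\log(p/p')-p+p'\ge(\sqrt p-\sqrt{p'})^2$, so $\eta(y)$ bounds the mean square distance between the square roots of the $r$- and $r^+$-averaged densities of $\bg_y$. Leaves move by at most $11T$. So passing from these densities on $Y$ to $f_{i,Y,y}$ and $\bar\rho_i$ changes them by $O(1/A)$ in total mean. Finally, $(\sqrt p-\sqrt{p'})^2\le|p-p'|$.

A bundle of positive weight is \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] $\omega_{i,Y}\le\kappa^2\sigma_{i,Y}/16$ at $x$, at $x'$, and on average over the switching times.
\item[(G2)] The means over the bundle of $\sum_{I\subset J}e_I$ and of $(\Delta_{i-1}+\Delta_i)(b)$ are at most $\kappa\eps T$.
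\item[(G3)] All but a proportion $\kappa$ of its leaves are stable.
\item[(G4)] Its heights over $x+U/2$, and those over $x+U$, lie in an interval of length $\kappa\eps U$.
\end{enumerate}

Divide the functions in the definition of $\omega$ by $\sqrt{\sigma_{i,Y}}$, and use the triangle and Cauchy--Schwarz inequalities. We see that (G1) implies $\sigma_{i,Y}\le4\bar\rho_i$. It also implies that the distribution of the bundle among the $r$-intervals is within $\kappa$, in $\ell^1$, of the uniform distribution on $Y$. This holds at $x$, at $x'$, and on average over the switching times.

We now bound the $\mu$-measure of the bundles that are not good.
\begin{itemize}
\item Those violating (G1) have measure $O(D/(\tau\kappa^2))$, by \eqref{hell}.
\item Let $Z$ be the union of those violating the first part of (G2). Lemma \ref{collar} applies in each $I\subset J$, since exceptional leaves start within $30T$ of an end of a window. Summing over $I$ and using \eqref{small} gives $(\kappa\eps/8-\tau)\mu(Z)\lesssim D$. With \eqref{Delta}, the bundles violating (G2) have measure $O(D/(\kappa\eps))$.
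\item Those violating (G3) have measure $O(D\log A/(\kappa^2\eps))$, by \eqref{small}.
\item Leaves of one side do not cross. So the bundles of side $i$ that start in one $r^+$-interval occupy, over any junction up to $x+U$, nonoverlapping intervals of total length at most $2r^+$. Thus (G4) fails for a proportion $O(1/(\kappa\eps A))$ of the windows in it. As $\sigma_{i,Y}\le4\bar\rho_i$, the bundles that satisfy (G1) but not (G4) have measure $O(\eps^2)$.
\end{itemize}
The total is $O(\kappa^2\sqrt\eps)$. Since $x$ is active, we can fix a split window $Y$ in which
\begin{equation}\label{bad}
\text{the bundles that are not good have total weight at most }\kappa\sqrt\eps.
\end{equation}

\subsection{Passing the colour from side to side}
We will show that the stable lines of slopes $1$ and $-1$ starting in $Y$ have the same colour. This contradicts the choice of $Y$.

A \emph{family} will mean a good bundle in $Y$, or the lines of one slope starting in $Y$, with its natural probability measure. \emph{Most} walks of a family means all but a proportion $O(\sqrt\kappa)$. The \emph{defect} of a walk $\gamma$ with respect to $j$ is
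$$d_j(\gamma)=\sum_{I\subset J}C_I(\gamma)+u_j(a)-w_j(b)\ge E_j(a,b)-O(\eps^2T).$$
We call a quantity \emph{small} if it is at most $O(\sqrt\kappa\,\eps T)$. By (G2), $d_{j-1}$ and $d_j$ are small for most leaves of a good bundle $j$. By (G4) and Lemma \ref{tame}, the tame walks of a family have one colour.

\begin{lemma}\label{mix}
Suppose that in each of two families most walks are tame and have small $d_j$, with the same $j$. Then the two families have the same colour.
\end{lemma}

\begin{proof}
Suppose not, and discard all other walks. Call a walk \emph{ready} at a switching time if its two adjacent cells have its colour and have mean slopes in $[-3,3]$. By Lemma \ref{tame} and \eqref{energy}, a tame walk is ready at all but a proportion $O(\kappa)$ of the switching times.

Both families are nearly uniform among the $r$-intervals of $Y$. So at each switching time we can pair off equal masses of ready walks of the two families lying in the same $r$-interval, and the mean of this mass over the switching times is at least $1/2$. Exchange the continuations of paired walks, using jumps of length at most $r$. Doing this at successive switching times gives a measure on walks over $J$ with the same distribution of steps, of starting points and of endpoints as before.

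Each exchange creates a piece of width $2t$ and bonus $t$, to which \eqref{uncap} applies. Its jump adds $O(r)$ to the charge and to the term $|J|q$. Let every other step be a piece by itself. By (K1) and the convexity of $q$, the integral of $E_j$ over the new walks is at most
$$O(\sqrt\kappa\,\eps T)-\frac T{5t}(\eps t-O(r))<0.$$
This is impossible, as $E_j\ge0$.
\end{proof}

Let $p_j$ be the mean of $u_j'$ over $Y$, so that $p_j-p_{j-1}=\sigma_{j,Y}$. By \eqref{bad} there are good bundles $j_-\le j_+$ whose intervals $[p_{j-1},p_j]$ meet $[-6,-4]$ and $[4,6]$, respectively.

\begin{lemma}\label{ends}
Most leaves of a good bundle $j$ with $j_-\le j\le j_+$ are tame. The bundle $j_\pm$ has the colour of the lines of slope $\pm1$.
\end{lemma}

\begin{proof}
Put $\lambda=\sqrt\kappa\,\eps T$, which is much larger than $r$. By (G1) and \eqref{bad}, for every $i$ the mean of $|(u_i')^{(r)}-p_i|$ over $Y$ is $O(\kappa)$. With (G1) and (G2), most leaves of bundle $j$ therefore satisfy
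$$|u_i(a\pm\lambda)-u_i(a)\mp p_i\lambda|\le\lambda/2,\qquad E_i(a,b)\le\lambda/4\qquad(i=j-1,j).$$
By (K1), $-\partial_aK'_J\ge7$ where $b-a>|J|$, and $-\partial_aK'_J\le3$ where $b-a<|J|$.

If such a leaf had $b-a\ge|J|+\lambda$, then $p_{j-1}\le6$ would give
$$E_{j-1}(a+\lambda,b)\le\lambda/4-7\lambda+6.5\lambda<0.$$
So $b-a<|J|+\lambda$. By symmetry $b-a>-|J|-\lambda$. If the leaf is stable, it is then tame by \eqref{energy}.

Let $j=j_+$. If $b-a\le|J|-\lambda$, then $p_j\ge4$ would give $E_j(a-\lambda,b)\le\lambda/4+3\lambda-3.5\lambda<0$. So $b$ is within $\lambda$ of $a+|J|$, and $E_j(a,a+|J|)$ is small. This remains true when $a$ is moved within its $r$-interval. By (G1) it therefore holds for most $a\in Y$. A stable line of slope $1$ has
$$d_j\le E_j(a,a+|J|)+\sav_J+O(\eps^2T),\qquad \sav_J\le\kappa\eps T.$$
Hence Lemma \ref{mix} applies to these lines and bundle $j_+$. The case $j_-$ is symmetric.
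\end{proof}

\begin{lemma}\label{link}
Consecutive good bundles $i<j$ between $j_-$ and $j_+$ have the same colour.
\end{lemma}

\begin{proof}
By Lemmas \ref{mix} and \ref{ends}, it suffices to show that $d_i$ is small for most leaves of bundle $j$. Put $\psi=u_{j-1}-u_i$, $\phi=w_{j-1}-w_i$ and $\lambda=\sqrt\eps\,T$. The functions $\psi$ and $\phi$ are nondecreasing and differ by $O(T)$. By \eqref{bad}, both have mean slope $O(\kappa\sqrt\eps)$ on $Y$. So their increments over length $\lambda$ have mean $O(\kappa\eps T)$ on $Y$. By (G1) at $x$ and $x'$, the numbers
$$\psi(a+\lambda)-\psi(a),\qquad\phi(b)-\phi(b-\lambda),\qquad E_{j-1}(a,b)$$
are small for most leaves of bundle $j$.

Take such a leaf, put $b'=b-\lambda$, and choose $a'$ with $E_i(a',b')=0$. Since $E_{j-1}(a',b')\ge0$, we have $\phi(b')\le\psi(a')$. If $a'>a$, then (K2) gives
\begin{align*}
\frac{(a'-a)\lambda}{|J|}&\le E_{j-1}(a,b)-E_{j-1}(a,b')-E_i(a',b)+\phi(b)-\phi(b')\\
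&\le O(\sqrt\kappa\,\eps T).
\end{align*}
So in every case $a'\le a+\lambda$. Therefore
$$d_i-d_{j-1}=\phi(b)-\psi(a)\le\phi(b)-\phi(b')+\psi(a+\lambda)-\psi(a)$$
is small.
\end{proof}

By Lemmas \ref{ends} and \ref{link}, the window $Y$ is not split. This contradiction proves Lemma \ref{round}, and with it Proposition \ref{propo}.

\begin{remark}
The exponent is decided in Lemma \ref{link}. The colour can be carried across bad bundles of total weight about $\sqrt\eps$, and spoiling a unit of weight costs about $\eps$ of area.
\end{remark}

\section{Construction}\label{construction}
We prove the upper bound in Theorem \ref{our}. The notation is independent of the previous sections. Like the order in \cite{CS}, ours is a variant of the Lebesgue order. Its tiles are thin, and their direction turns slowly with the scale.

Let $M$ be a power of $2$ comparable to $(\log n)^{1/3}$. Let $w_0\in[2n,4n)$ be a power of $2$, put $w_k=2^{-k}w_0$, and let $L$ be least with $2Mw_L<1$. Let $e_k,\nu_k$ be the standard basis rotated by $\pi k/M$. Order the points $p$ lexicographically by the sequence
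$$\lfloor p\cdot\nu_k/w_k\rfloor,\quad\lfloor p\cdot e_k/(Mw_k)\rfloor\qquad(k=0,\dots,L).$$
These two entries describe the \emph{long cuts} and the \emph{short cuts} of level $k$. A \emph{tile} is a set of points of the plane with a common initial part of the sequence. Tiles are convex. Up to level $k$, the cutting lines have at most $M$ directions. In each direction they are equally spaced, and the reciprocals of the spacings add up to $O(1/w_k)$. So a disc of radius $2w_k$ meets $O(M^2)$ tiles.

Let $\Gamma$ be a shortest path through a set $X$ of grid points, and let $\Lambda$ be its length. For a dyadic square $B$ of side $|B|$ meeting $\Gamma$, choose a narrowest strip containing $\Gamma\cap3B$, and let $\beta(B)|B|$ be its width. Jones's theorem \cite{J} states that
\begin{equation}\label{jones}
\sum_B\beta(B)^2|B|\lesssim\Lambda.
\end{equation}
Put $\lambda_k(B)=1/(1+M\varphi)$, where $\varphi\in[0,\pi/2]$ is the angle between the strip and $e_k$. Let $k_0$ be the first level with $w_{k_0}\le\diam\,\Gamma$.

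\begin{lemma}\label{turn}
For integers $j,m$ with $2^j\le8M$,
$$\sum_{k=k_0}^L\ \sum_{|B|=2^jw_k}|B|\lambda_{k+m}(B)\lesssim(L/M+M^2)(\log L)^2\Lambda.$$
\end{lemma}

\begin{proof}
Squares with $|B|>\diam\,\Gamma$ contribute $O(M\Lambda)$. Those with $\beta\ge1/M$ contribute $O(M^2\Lambda)$, by \eqref{jones}. For each other square, follow $\Gamma$ from a point of $B$ until it first reaches distance $|B|/2$. The chord of this arc makes angle $O(1/M)$ with the strip.

Divide the squares into $O(\log L)$ classes, by position modulo $3$ and by level modulo $\lceil\log_2L\rceil$, and fix a class. Its arcs of one level are disjoint. Let $\Gamma_k$ be the polygon inscribed in $\Gamma$ whose vertices are the ends of its arcs of levels at most $k$. In each level, the arcs containing an earlier vertex contribute $O(\Lambda/L)$. The chords of the other arcs are edges of $\Gamma_k$.

Put $\alpha=\pi/M$ and
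$$f(\varphi)=M\big(|\sin(\varphi-\alpha)|+|\sin(\varphi+\alpha)|-2\cos\alpha\,|\sin\varphi|\big).$$
On $[-\pi/2,\pi/2]$ this equals $2M\sin((\alpha-|\varphi|)_+)$. For $i$ modulo $M$ let $F_k(i)=\sum|e|f(\varphi_e-i\alpha)$, summed over the edges $e$ of $\Gamma_k$, where $\varphi_e$ is the direction of $e$. Then $\sum_iF_k(i)\lesssim\Lambda$. Each sum $\sum|e||\sin(\varphi_e-i\alpha)|$ is nondecreasing in $k$ and at most $\Lambda$. So $F_k(i)$ has total variation $O(M\Lambda)$ in $k$.

Group the levels in runs of $M$, and compare each level with the first of its run. For every $i$ we get $\sum_kF_k(k+i)\lesssim(L/M+M^2)\Lambda$. The edges of $\Gamma_k$ contribute $O(\sum_{|i|\le M/2}F_k(k+m+i)/(1+|i|))$ to the sum in the lemma. Now sum over $k$ and over the classes.
\end{proof}

Consider the tiles $Q$ just before the long cuts, or just before the short cuts, of a level $k>k_0$. They have diameter at most $4Mw_k$ and width $O(w_k)$ in direction $\nu_k$, so each is cut into $O(1)$ parts. If $d(Q)=\diam(\Gamma\cap Q)>0$, assign $Q$ to a dyadic square $B$ meeting $\Gamma\cap Q$ with $d(Q)\le|B|<2d(Q)$.

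\begin{lemma}\label{count}
At most $O(1+M\beta(B))$ of these tiles are assigned to $B$.
\end{lemma}

\begin{proof}
Each contains a chord of $\Gamma\cap3B$ longer than $|B|/2$. Its projection to the axis of the strip, or to the perpendicular axis if $\beta>1/10$, covers one of $O(1)$ fixed intervals of length $|B|/10$. The chords over one interval are disjoint, and consecutive ones are separated by a cutting line. That line makes angle $O(\beta)$ with the strip and meets a fixed transversal segment of length $O(\beta|B|)$. A line serves at most two consecutive pairs. There are $O(1+M\beta)$ possible directions, and so $O(1+M\beta+\beta|B|/w_k)=O(1+M\beta)$ such lines.
\end{proof}

After either kind of cut of level $k$, define a \emph{route} as follows. Go through the tiles that meet $\Gamma$ in their order. In each, visit a lowest and then a highest point of the closure of $\Gamma\cap Q$, measured in direction $\nu_k$. After level $k_0$ the route has length $O(M^2\Lambda)$. After level $L$ the tiles have diameter less than $1$, and $|X|\lesssim\Lambda$. So $\cost(X)$ is at most the length of the last route plus $O(\Lambda)$.

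Each passage from one route to the next adds at most $O(d(Q))$ for each tile $Q$. Only $O(M^2\Lambda/w_k)$ tiles meet $\Gamma$, so those with $d(Q)\le w_k/L^2$ contribute $O(\Lambda)$ over all levels. For the others, $|B|/w_k$ takes $O(\log L)$ values. We treat each value separately.

\emph{Long cuts.} Let $Q$ be assigned to $B$, and let $\varphi$ be the angle in $\lambda_k(B)$. Go from the old lowest point of $Q$, through the new route points of its parts, to its old highest point. This path has $O(1)$ legs, each nondecreasing in direction $\nu_{k-1}$ or $\nu_k$. If $\varphi\ge2\pi/M$, these two directions orient the strip in the same way. Each leg then moves across the strip, or backwards along it, by $O(\beta|B|/\varphi)$, and the route grows by at most a constant times this. For any $\varphi$, the growth is thus $O(|B|\lambda_k(B)(1+M\beta))$. By Lemma \ref{count}, the tiles assigned to $B$ contribute
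$$O\big(|B|(\lambda_k(B)+M^2\beta(B)^2)\big).$$

\emph{Short cuts.} Only tiles in which $\Gamma$ is divided by a cut matter. Those assigned to $B$ contribute $O(|B|+|B|M^2\beta(B)^2)$. To sum the terms $|B|$, take a dyadic square $B^*$ of side $8Mw_k$, and consider the relevant squares $B\subset B^*$ of the given size.

Each of these lies within $O(|B|)$ of one of the $O(1)$ segments in which a short cut meets the strip of $B^*$ inside $3B^*$. These segments have length $O(|B^*|\lambda_{k+M/2}(B^*)(1+M\beta(B^*)))$. Also $|B|\lesssim|B^*|\lambda_k(B^*)(1+M\beta(B^*))$, because tiles have width $O(w_k)$. So the sum of these sides $|B|$ is
$$O\big(|B^*|(\lambda_k(B^*)+\lambda_{k+M/2}(B^*)+M^2\beta(B^*)^2)\big).$$

Adding everything by \eqref{jones} and Lemma \ref{turn}, we obtain
$$\cost(X)\lesssim(L/M+M^2)(\log L)^3\Lambda\lesssim(\log n)^{2/3}(\log\log n)^3\,\tsp(X).$$
This completes the proof of Theorem \ref{our}.

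\end{document}
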